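# The Nonlinear Stability of Plane Waves in Relativistic Nonlinear Electrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that plane pulses of arbitrary amplitude and polarization are globally stable solutions of the Maxwell–Born–Infeld (MBI) system in $1+3$ dimensions, under small localized perturbations without symmetry. The same holds in every Lorentz-invariant Lagrangian electrodynamics with a Maxwellian weak-field limit, birefringent or not, provided that the equations are hyperbolic along the pulse. The perturbation obeys uniform Sobolev bounds, decays at almost the linear rate, and scatters. We also show that every global plane-symmetric MBI solution whose data are supported in a slab is stable.

## 1. Introduction

Let $F$ be a two-form on Minkowski space $(\mathbb R^{1+3},g)$. Set $F_{(1)}=F$, $F_{(2)}=\star F$ and $\langle F,F'\rangle=\frac12F_{\mu\nu}F'^{\mu\nu}$. The two invariants of $F$ are $I_a(F)=\frac12\langle F,F_{(a)}\rangle$. We consider Lagrangians
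$$\mathscr L=-I_1+W(I_1,I_2),\qquad W(0)=0,\quad dW(0)=0,$$
with $W$ smooth near the origin. Writing $W_a=\partial W/\partial I_a$, the field equations are
$$dF=0,\qquad \partial_\mu G^{\mu\nu}=0,\qquad G=F-W_aF_{(a)}.\tag{1.1}$$
The MBI system has $\mathscr L=1-(1+2I_1-I_2^2)^{1/2}$, so that $W''(0)$ is the identity matrix. The weak-field Heisenberg–Euler system has $W=c(4I_1^2+7I_2^2)$ with $c>0$.

An observation going back to Schrödinger [Sc] is that a linear Maxwell field with vanishing invariants solves (1.1) for every $W$. The basic examples are the **plane waves**
$$\bar F=du\wedge\big(A_2(u)\,dx^2+A_3(u)\,dx^3\big),\qquad u=t-x^1.\tag{1.2}$$
They have infinite energy and do not decay in time, so the small-data theory does not apply to them. We ask whether they are stable. Our assumptions on the smooth profile $A$ are
$$|A^{(n)}(u)|\le C_n(1+|u|)^{-3}\qquad(n\ge0),\tag{1.3}$$
$$1+w_-|A(u)|^2\ge c_0>0,\tag{1.4}$$
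where $w_-$ is the smaller eigenvalue of $W''(0)$. The constants $C_n$ may be arbitrarily large. The precise results are Theorems 1 and 2 in Section 8.

> **Main Results.** Every plane wave satisfying (1.3)–(1.4) is globally stable. If $N\ge7$ and the initial perturbation is small in $H^N\cap\langle x\rangle^{-1}L^2$, then the solution exists for all $t\ge0$. The perturbation stays small in $H^N$, decays like $t^{-1+2/N}$, and approaches a linear Maxwell field. For the MBI system, the same conclusions hold around every smooth global plane-symmetric solution whose data are supported in a slab, including those that describe colliding pulses.

**Remark 1.1.** If $W''(0)\ge0$, as in both examples above, then (1.4) holds at every amplitude. In general, (1.4) is exactly the condition for hyperbolicity with respect to $t$ along the wave; see Remark 3.3.

**Remark 1.2.** We make no claim about profiles that do not decay, such as periodic ones.

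### 1.1. Comparison with related work

Speck [Sp1] proved that the zero solution of the MBI system is stable; see also the earlier work of Chae and Huh [CH]. Small-data results were later obtained for nonlinear electrodynamics coupled to gravity [Sp2] and for the MBI system on Schwarzschild spacetime [Pa]. Anjolras [An] treated perturbations of constant Born–Infeld fields. Plane-symmetric MBI solutions were studied within their symmetry class by Brenier [Br]. We know of no earlier global stability theorem, outside of symmetry, for a nonconstant plane wave of a nonlinear system (1.1).

The closest results concern other equations. Abbrescia and Wong [AW] proved that compactly supported plane waves of the scalar membrane equation are stable under compactly supported perturbations in three or more space dimensions; see also Liu and Zhou [LZ]. The membrane equation has a single characteristic cone and is linearly degenerate. A general system (1.1) has neither property [Bo]. Anderson and Zbarsky [AZ] found both stable and unstable plane waves for semilinear systems satisfying the null condition. The null condition alone therefore does not decide our question.

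Our method comes from [Sp1]. That paper works with $F$ rather than with a potential, and builds its energies from Christodoulou's canonical stress [Ch]. It uses two multipliers. The Morawetz field gives decay for small fields, as in [CK], and a multiplier formed with the reciprocal Born–Infeld metric gives local existence for large fields. We combine the two constructions into one multiplier. We also use a planar version of Alinhac's ghost weight [Al].

### 1.2. Difficulties in commuting with the Lorentz group

Radiation travelling almost parallel to the pulse stays inside it for an arbitrarily long time, in the region $|u|\lesssim1$, $|(x^2,x^3)|\lesssim\sqrt t$. There the linearized equations differ from Maxwell's by terms of order one, and the nonlinearity is quadratic rather than cubic. Moreover, each rotation or boost applied to $\bar F$ can cost a factor $\sqrt t$. For this reason we commute only with translations.

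### 1.3. Comments on the analysis

Let $k=\partial_t+\partial_1$. The reciprocal Born–Infeld metric of (1.2) is $g^{-1}-|A|^2k\otimes k$. Given a timelike vectorfield, we lower its index with $g$ and raise it with $g^{-1}-\kappa|A|^2k\otimes k$, where $\kappa$ is large. The resulting multiplier has a positive canonical energy density for both polarizations, however close to null the original vectorfield is.

We apply this construction to the Morawetz field for the undifferentiated perturbation, and to $\partial_t$ for its derivatives. Because of the Lagrangian structure, the large error terms involve only quantities that appear in the flux through the planes $\{u=\text{const}\}$. A bounded weight in $u$ absorbs them. The remaining errors are harmless if the $W^{1,\infty}$ norm of the perturbation is square integrable in time. That decay follows from the two energies by comparison with the linear Maxwell flow.

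### 1.4. Outline of the article

Section 2 fixes notation, and Section 3 describes the perturbation equations. Section 4 constructs the currents and proves their positivity. Section 5 derives decay from the energies, and Section 6 bounds the energies. Section 7 gives the local theory. Section 8 proves the theorems.

## 2. Notation

We use inertial coordinates, with $g=\mathrm{diag}(-1,1,1,1)$, $x_\perp=(x^2,x^3)$, $r=|x|$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. The indices $j,l$ take the values $2,3$, and $a,b,c$ the values $1,2$. Elements of $\mathbb R^2$ are identified with one-forms $\xi_jdx^j$. The symbol $\nabla$ denotes spatial derivatives, and $\partial^\alpha$ spacetime derivatives.

We put $T=\partial_t$. Note that $g(k,\cdot)=-du$. For a vector $V$ we write $\vec V$ for its spatial part, $V_\perp=(V^2,V^3)$, and $V^u=V^0-V^1$.

A two-form $f$ has electric and magnetic parts $E_i=f_{i0}$ and $B_i=\frac12\epsilon_{imn}f_{mn}$. We set $|f|^2=|E|^2+|B|^2$ and $i_Vf=f(V,\cdot)$. The Maxwell energy-momentum tensor of $f$ is
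$$Q_{\mu\nu}=f_{\mu\zeta}f_\nu{}^\zeta-g_{\mu\nu}I_1(f).$$
The electric and magnetic parts of $G$ are denoted by $D$ and $H$.

We fix an open interval $\mathcal U$ containing $\operatorname{supp}A$, possibly $\mathcal U=\mathbb R$, and set
$$\chi(u)=\mathbf 1_{\mathcal U}(u)\langle u\rangle^{-2}.$$
Implicit constants may depend on $W$, $A$, $\mathcal U$ and $N$, but not on time.

## 3. The Perturbation Equations

In this section, we decompose two-forms relative to the direction of the wave and identify the structure of the equations.

### 3.1. The null decomposition

The **good components** of a two-form $f$ are
$$\beta_j=f(k,\partial_j),\qquad \rho=f(T,k),\qquad \sigma=f_{23},$$
and we write $|f|_k^2=|\beta|^2+\rho^2+\sigma^2$. They vanish exactly on the forms $du\wedge\xi$ with $\xi\in\mathbb R^2$. We complete them to linear coordinates by adding $f_{02}$ and $f_{03}$. Hodge duality rotates each of the pairs $\beta$ and $(\rho,\sigma)$ through a right angle. We also have
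$$\langle du\wedge\xi,f\rangle=-\xi\cdot\beta\qquad(\xi\in\mathbb R^2).\tag{3.1}$$

**Lemma 3.1.** *For every two-form $f$,*
$$Q(T,k)=\tfrac12|f|_k^2,\qquad Q(k,k)=|\beta|^2,\qquad Q(k,\partial_j)=f_{jl}\beta_l-\rho\beta_j.\tag{3.2}$$
*If $V$ is future-directed and timelike, then*
$$2V^uQ(k,V)=(V^u\rho-V_\perp\cdot\beta)^2+(V^u\sigma+V^2\beta_3-V^3\beta_2)^2-g(V,V)|\beta|^2,\tag{3.3}$$
$$Q(T,V)\ge\frac{-g(V,V)}{4V^0}|f|^2,\qquad Q(T,V)\ge\frac1{2V^0}\sum_jf(V,\partial_j)^2,\tag{3.4}$$
$$V^0|I(f)|^2\le|f|^2\,Q(T,V).\tag{3.5}$$

*Proof.* We have $i_kf=\beta-\rho\,du$ and, for every vector $V$,
$$Q(T,V)=\tfrac12V^0|f|^2-\vec V\cdot(E\times B).$$
These give (3.2). Inserting $V=V^uT+V^1k+V^j\partial_j$ and completing squares gives (3.3).

The first bound in (3.4) follows from $Q(T,V)\ge\frac12(V^0-|\vec V|)|f|^2$. For the second, the spatial part of $i_Vf$ is $-(V^0E+\vec V\times B)$, and its squared length is at most $2V^0Q(T,V)$. Finally,
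$$|I(f)|^2=\tfrac14|f|^4-|E\times B|^2\le|f|^2\big(\tfrac12|f|^2-|E\times B|\big),$$
which implies (3.5). ∎

### 3.2. The structure of the equations

We have $\bar F_{(a)}=du\wedge A_{(a)}$, where $A_{(1)}=A$ and $A_{(2)}$ are orthogonal and of equal length. Write $F=\bar F+f$, with $|f|$ small. Then
$$I_a(F)=\ell_a+I_a(f),\qquad \ell_a=-A_{(a)}\cdot\beta,\qquad|\ell|=|A||\beta|.\tag{3.6}$$
From now on, $W$ and $W_a$ are evaluated at $I(F)$. The system (1.1) becomes
$$df=0,\qquad\partial_\mu\mathcal G^{\mu\nu}=0,\qquad \mathcal G:=G-\bar F=f-W_aF_{(a)}.\tag{3.7}$$
Here $\mathcal G$ is the gradient in $f$, with respect to $\langle\cdot,\cdot\rangle$, of
$$\Lambda=I_1(f)-W(I(\bar F+f)).$$
Define the symmetric $2\times2$ matrix
$$M(u)=W_{ab}(0)A_{(a)}\otimes A_{(b)}.$$
Its eigenvalues are those of $|A|^2W''(0)$, so (1.4) says that $1+M\ge c_0$. We may assume $c_0\le1$.

**Lemma 3.2.** *We have*
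$$W(I(\bar F+f))=\tfrac12M(\beta,\beta)+P_3(u,f)+P_4(u,f).$$
*Here $P_3$ is a cubic form in $f$, each monomial of which contains at least two good components. Its coefficients and all their derivatives are $O(\chi)$. The term $P_4$ is a quartic form whose coefficients are smooth functions of $(u,f)$, bounded together with their derivatives. Consequently,*
$$\mathcal G=f+du\wedge M\beta-\partial_fP_3-\partial_fP_4.\tag{3.8}$$

*Proof.* Taylor's formula and (3.6) give the expansion, with
$$P_3=W_{ab}(0)\ell_aI_b(f)+\tfrac16W_{abc}(0)\ell_a\ell_b\ell_c.$$
Every monomial of $I_b(f)$ contains a good component, since $I_b(du\wedge\xi)=0$ for $\xi\in\mathbb R^2$. Formula (3.8) follows from (3.1). ∎

**Remark 3.3.** Freeze $u$, and let $Mv=mv$ with $v\ne0$. For a covector $\xi$ with $\xi(k)\neq0$, the form
$$\xi\wedge\Big(v+\frac{\xi_\perp\cdot v}{\xi(k)}du\Big)\exp(i\xi_\mu x^\mu)$$
solves the linearization of (3.7) precisely when $g^{-1}(\xi,\xi)=m\,\xi(k)^2$. Thus there is one characteristic cone for each eigenvalue of $M$. For $\xi_1=0$, the relation reads $(1+m)\xi_0^2=|\xi_\perp|^2$. If $1+m<0$, there are modes with arbitrarily fast exponential growth. If $1+m=0$, then $dt$ is characteristic. Hence (1.4) cannot be relaxed within the hyperbolic theory.

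### 3.3. The variables $(D,B)$

The map $(E,B)\mapsto(D,B)$ is the identity on the closure of the set of values of $\bar F$. By (3.8), $\partial D/\partial E=\mathrm{diag}(1,1+M)$ there. The map is therefore a diffeomorphism near this compact set, and (1.1) takes the form
$$\partial_tD=\operatorname{curl}H,\qquad\partial_tB=-\operatorname{curl}E,\qquad\operatorname{div}D=\operatorname{div}B=0.\tag{3.9}$$

Let $\tilde f$ be the two-form with electric part $D-\bar D$ and magnetic part $B-\bar B$. Each of $f$ and $\tilde f$ is a smooth function of $u$ and the other, and they vanish together. For solutions that are small in $H^N$, (3.7), (3.9) and the usual product estimates give
$$|\tilde f-f|\lesssim|I(F)|,\qquad|\partial_tf|\lesssim|f|+|\nabla f|,\qquad \sum_{|\alpha|\le N}\|\partial^\alpha f(t)\|_{L^2}\approx\|\tilde f(t)\|_{H^N}.\tag{3.10}$$

## 4. The Canonical Stress

In this section, we compute the divergence of the canonical stress of $\Lambda$. We then construct multipliers for which its quadratic part is positive.

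### 4.1. The divergence identity

Define
$$S^\mu{}_\nu=\mathcal G^{\mu\zeta}f_{\nu\zeta}-\delta^\mu_\nu\Lambda.$$
The identity $(\star f)^{\mu\zeta}f_{\nu\zeta}=\delta^\mu_\nu I_2(f)$ shows that
$$S^\mu{}_\nu=(1-W_1)Q^\mu{}_\nu-W_a\bar F_{(a)}^{\mu\zeta}f_{\nu\zeta}+\delta^\mu_\nu\big(W-W_aI_a(f)\big).\tag{4.1}$$
If $P$ is a divergence-free two-form and $f$ is closed, Cartan's formula gives
$$\partial_\mu\big(P^{\mu\zeta}f_{\nu\zeta}V^\nu\big)=\langle P,\mathcal L_Vf\rangle.\tag{4.2}$$

**Lemma 4.1.** *If $f$ solves (3.7) and $V$ is a conformal Killing field, then*
$$\partial_\mu(S^\mu{}_\nu V^\nu)=W_a\langle f_{(a)},\mathcal L_V\bar F\rangle+(\operatorname{div}V)\big(W-W_aI_a(F)\big).\tag{4.3}$$
*In particular, $S^\mu{}_\nu k^\nu$ is divergence-free.*

*Proof.* The Lie derivative $\mathcal L_V$ commutes with $\star$ on two-forms. Hence every two-form $P$ satisfies
$$(V+\operatorname{div}V)I_a(P)=\langle P_{(a)},\mathcal L_VP\rangle.$$
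Taking $P=f$ and $P=F$ gives
$$\partial_\mu(\Lambda V^\mu)=\langle\mathcal G,\mathcal L_Vf\rangle-W_a\langle F_{(a)},\mathcal L_V\bar F\rangle-(\operatorname{div}V)\big(W-W_aI_a(F)\big).$$
Taking $P=\bar F$ gives $\langle\bar F_{(a)},\mathcal L_V\bar F\rangle=0$. Subtract the displayed identity from (4.2) with $P=\mathcal G$. ∎

### 4.2. Positivity properties

Let $h=\kappa|A(u)|^2$. For a future-directed timelike vectorfield $V$, define
$$\widehat V=V+hV^uk.\tag{4.4}$$
The part of $-S^\mu{}_\nu Y^\nu$ that is quadratic in $f$ is
$$L_Y^\mu[f]=-(f+du\wedge M\beta)^{\mu\zeta}f_{\nu\zeta}Y^\nu+\tfrac12Y^\mu\big(\langle f,f\rangle-M(\beta,\beta)\big).$$

**Proposition 4.2.** *Let $\kappa$ be sufficiently large, depending only on $W$ and $c_0$. For $Y=\widehat V$ we have, uniformly in $V$,*
$$L^0_Y[f]\approx Q(T,Y),\qquad Y^0|\ell|^2\lesssim Q(T,Y),\qquad L^u_Y[f]\ge Q(k,V).\tag{4.5}$$

*Proof.* Put $z_j=f(Y,\partial_j)/Y^0$. Then
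$$\begin{aligned}L_Y^0&=Q(T,Y)+Y^0M(\beta,z)-\tfrac12Y^0M(\beta,\beta)\\&=Q(T,Y)+\tfrac12Y^0M(z,z)-\tfrac12Y^0M(z-\beta,z-\beta).\end{aligned}\tag{4.6}$$
The vector $Y$ is future-directed and timelike, with $Y^u=V^u$ and $-g(Y,Y)\ge2h(Y^u)^2$. By (3.2) and (3.4), $Q(T,Y)$ dominates each of
$$\tfrac12Y^0|z|^2,\qquad \tfrac12hY^u\sigma^2,\qquad \frac{h(Y^u)^2}{2Y^0}|f|^2.$$

Next, $Y-Y^0k=-Y^u\partial_1+Y^j\partial_j$ and $|Y_\perp|^2\le2Y^0Y^u$. Therefore
$$(Y^0)^2|z-\beta|^2\le2(Y^u)^2|f|^2+4Y^0Y^u\sigma^2,$$
and so
$$Y^0|A|^2|z-\beta|^2\le12\kappa^{-1}Q(T,Y).$$
Since $M\ge-(1-c_0)$, formula (4.6) now gives
$$L^0_Y\ge\big(c_0-6\kappa^{-1}\|W''(0)\|\big)Q(T,Y).$$
The same bounds for $z$ and $z-\beta$ give $L_Y^0\lesssim Q(T,Y)$ and the second assertion.

Finally,
$$L^u_Y=Q(k,V)+V^u\big(h|\beta|^2-\tfrac12M(\beta,\beta)\big),$$
and the last term is nonnegative when $\kappa\ge\|W''(0)\|$. ∎

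For small $f$, there is a constant $C_W$ depending only on $W$ such that
$$|W-W_aI_a(f)|\le C_W\big(|\ell|^2+|I(f)|^2\big).\tag{4.7}$$
We now fix $\kappa$ so that Proposition 4.2 holds and $\kappa\ge4C_W$.

## 5. Norms and the Decay Estimate

In this section, we define the norm used in the global argument and show that it controls decay.

The Morawetz field $K=(1+t^2+r^2)\partial_t+2tx^i\partial_i$ is timelike and conformal Killing, with $\operatorname{div}K=8t$. From now on,
$$X=\widehat T,\qquad Y=\widehat K,\qquad e=Q(T,Y),\qquad\Phi=Q(k,Y).$$
We define
$$\mathcal N(t)^2=\sum_{|\alpha|\le N}\|\partial^\alpha f(t)\|_{L^2}^2+\int_{\mathbb R^3}e(t,x)\,dx.$$
We have $e\ge Q(T,K)$ and $Y^0\approx1+t^2+r^2$. By (3.5), (3.6) and (4.5),
$$Y^0|\ell|^2\lesssim e,\qquad Y^0|I(f)|^2\le|f|^2e,\qquad Y^0|I(F)|^2\lesssim e.\tag{5.1}$$

**Proposition 5.1.** *If $f$ solves (3.7) and $\mathcal N(t)$ is sufficiently small, then*
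$$\|\nabla^nf(t)\|_{L^\infty}\lesssim\langle t\rangle^{-1+(n+2)/N}\mathcal N(t),\qquad0\le n\le N-2.$$

*Proof.* By Sobolev embedding and Section 3.3, it suffices to estimate $\tilde f$ at a fixed time $t\ge1$. Let $\Xi$ be the linear Maxwell field that equals $\tilde f$ at that time. It exists because $\tilde f$ satisfies the linear constraints.

By (3.10) and (5.1), $\int Q[\tilde f](T,K)\,dx\lesssim\mathcal N(t)^2$. The linear flow conserves both this integral and the $H^N$ norm. Therefore
$$\|\langle x\rangle\Xi(0)\|_{L^2}+\|\Xi(0)\|_{H^N}\lesssim\mathcal N(t).$$

Let $\Xi_\lambda$ be a smooth truncation of $\Xi$ to frequencies $\lesssim\lambda$, where $\lambda\ge1$. Then
$$\|\nabla^n(\Xi-\Xi_\lambda)(t)\|_{L^\infty}\lesssim\lambda^{n+3/2-N}\mathcal N(t),\qquad\|\langle x\rangle\nabla^m\Xi_\lambda(0)\|_{L^2}\lesssim\lambda^m\mathcal N(t).$$
Kirchhoff's formula gives
$$|\nabla^n\Xi_\lambda(t,x)|\lesssim t^{-1}\int_{|y-x|=t}\big(|\nabla^n\Xi_\lambda(0)|+|\nabla^{n+1}\Xi_\lambda(0)|\big)\,dS(y).$$

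On any sphere of radius $t\ge1$ we have
$$\int|\varphi|^2dS\lesssim\|\varphi\|_{L^2(\mathbb R^3)}\|\varphi\|_{H^1(\mathbb R^3)},\qquad\int\langle y\rangle^{-2}dS\lesssim\log(2+t).$$
The first is the trace inequality. The second holds because the part of the sphere in $\{|y|\le R\}$ has area $\lesssim\min(R^2,t^2)$. By Cauchy–Schwarz,
$$|\nabla^n\Xi_\lambda(t,x)|\lesssim t^{-1}\big(\log(2+t)\big)^{1/2}\lambda^{n+3/2}\mathcal N(t).$$
Choose $\lambda=t^{1/N}$. ∎

## 6. Energy Estimates

In this section, we prove the a priori bound on which the theorems rest.

**Proposition 6.1.** *Let $N\ge7$. There are $\eta>0$ and $C_*>0$ with the following property. If $t_*\ge1$ and $f\in C^\infty([0,t_*];H^\infty)$ solves (3.7) with $\sup_{[0,t_*]}\mathcal N\le\eta$, then*
$$\sup_{[0,t_*]}\mathcal N\le C_*\mathcal N(0).$$

The proposition follows from Lemmas 6.2 and 6.3 below, in which we assume its hypotheses. By Proposition 5.1 and (3.10),
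$$|f|+|\partial f|\lesssim\eta\langle t\rangle^{-4/7}.\tag{6.1}$$

For a large constant $\gamma$, let
$$w(u)=\exp\Big(-\gamma\int_{-\infty}^u\chi\Big).$$
This weight lies between $\exp(-\pi\gamma)$ and $1$. The currents $J$ used below are integrable on each time slice, and the divergence theorem gives
$$\int_{\{t\}\times\mathbb R^3}wJ^0+\gamma\int_0^t\!\!\int w\chi J^u=\int_{\{0\}\times\mathbb R^3}wJ^0+\int_0^t\!\!\int w\,\partial_\mu J^\mu.\tag{6.2}$$
We always choose $\gamma$ before $\eta$.

### 6.1. The weighted energy

**Lemma 6.2.** *For $t\le t_*$, we have $\int e(t,x)\,dx\lesssim\int e(0,x)\,dx$.*

*Proof.* Let $J^\mu=-S^\mu{}_\nu Y^\nu$. We claim that
$$J^0\approx e,\qquad J^u\ge\tfrac12\Phi-C|f|^2e,\qquad|\partial_\mu J^\mu|\lesssim\chi\Phi+|f|^2e.\tag{6.3}$$
Given (6.3), a large $\gamma$ absorbs the term $\chi\Phi$ in (6.2). The lemma then follows from Gronwall's inequality, since $\|f\|_{L^\infty}^2$ is integrable in time by (6.1).

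*The density.* By (4.1),
$$\begin{aligned}J^0-L^0_Y={}&-W_1e+\big(W_a-W_{ab}(0)\ell_b\big)\bar F_{(a)}^{0\zeta}f_{\nu\zeta}Y^\nu\\&-Y^0\big(W-\tfrac12W_{ab}(0)\ell_a\ell_b-W_aI_a(f)\big).\end{aligned}$$
By (3.4), $|\bar F_{(a)}^{0\zeta}f_{\nu\zeta}Y^\nu|\lesssim(Y^0e)^{1/2}$. Hence
$$|J^0-L_Y^0|\lesssim|f|e+\big(|\ell|^2+|I(f)|\big)(Y^0e)^{1/2}+Y^0\big(|\ell|^3+|\ell||I(f)|+|I(f)|^2\big).$$
This is $O(|f|e)$ by (5.1). Proposition 4.2 then gives $J^0\approx e$.

*The flux.* Since $\bar F_{(a)}^{\mu\zeta}\partial_\mu u=0$,
$$J^u=(1-W_1)\Phi-K^u\big(W-W_aI_a(f)\big).$$
We have $\Phi=Q(k,K)+\kappa K^u|\ell|^2$ and $K^u\le2Y^0$. The second bound in (6.3) follows from (4.7), (5.1) and $\kappa\ge4C_W$.

*The divergence.* Put $\Omega=(-g(K,K))^{1/2}$. Direct computation gives
$$\Omega^2=(1+r^2-t^2)^2+4t^2,\qquad K^u=1+u^2+|x_\perp|^2=(1+r^2-t^2)+2tu.$$
Thus $\max(1,2t)\le\Omega\le Y^0$, and $K^u\le\langle u\rangle\Omega$ by Cauchy–Schwarz. Apply (3.3) with $V=K$, noting that $K_\perp=2tx_\perp$ and $|x_\perp|^2\le K^u$. We obtain
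$$\Omega|\beta|^2\le2\langle u\rangle\Phi,\qquad|x_\perp|(|\rho|+|\sigma|)\lesssim\Phi^{1/2}+\Omega|\beta|.$$
The quantity $\Theta=\langle u\rangle\Omega|\beta|+|x_\perp|(|\rho|+|\sigma|)$ therefore satisfies
$$\Theta\lesssim\langle u\rangle^{3/2}(\Omega\Phi)^{1/2},\qquad|\beta|\Theta\lesssim\langle u\rangle^2\Phi.\tag{6.4}$$

Lemma 4.1, applied to $K$ and to $k$, gives
$$-\partial_\mu J^\mu=W_a\langle f_{(a)},\mathcal L_K\bar F\rangle+8t\big(W-W_aI_a(F)\big)+S^\mu{}_\nu k^\nu\partial_\mu(hK^u).\tag{6.5}$$
By Cartan's formula,
$$\mathcal L_K\bar F=du\wedge\big(K^uA'+2(u+t)A\big)+2(x^jdx^j)\wedge A+2(A\cdot x_\perp)\,du\wedge dt.$$
These three forms pair only with $\beta$, $\sigma$ and $\rho$, respectively. Hence
$$|\langle f_{(a)},\mathcal L_K\bar F\rangle|\lesssim\mathbf 1_{\mathcal U}\langle u\rangle^{-3}\Theta.$$
Since $|W_a|\lesssim|A||\beta|+|I(f)|$, (6.4) bounds the first term in (6.5) by $C(\chi\Phi+\Omega|I(f)|^2)$. The second term is $O(\Omega|A|^2|\beta|^2+\Omega|I(f)|^2)$ and obeys the same bound.

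For the third term, (4.1) gives
$$S^\mu{}_\nu k^\nu\partial_\mu u=-(1-W_1)|\beta|^2,\qquad S^j{}_\nu k^\nu=(1-W_1)Q(k,\partial_j).$$
Also, $d(hK^u)=(h'K^u+2uh)\,du+2hx^jdx^j$. By (3.2) and (6.4), the third term is therefore
$$O\big(\mathbf 1_{\mathcal U}\langle u\rangle^{-6}|\beta|\Theta\big)=O(\chi\Phi).$$
Finally, $\Omega|I(f)|^2\le|f|^2e$ by (5.1). This proves (6.3). ∎

### 6.2. The higher-order energies

Define
$$\mathcal E=\sup_{[0,t_*]}\sum_{|\alpha|\le N}\|\partial^\alpha f\|^2_{L^2},\qquad\mathcal F=\sum_{|\alpha|\le N}\int_0^{t_*}\!\!\int\chi\,|\partial^\alpha f|_k^2.$$

**Lemma 6.3.** *We have $\mathcal E+\mathcal F\lesssim\mathcal N(0)^2$.*

*Proof.* For $|\alpha|\le N$, put $\dot f=\partial^\alpha f$ and write
$$\partial^\alpha\mathcal G=\mathcal G'\dot f+R,$$
where $\mathcal G'$ is the derivative of $\mathcal G$ in $f$ at fixed $u$. The operator $\mathcal G'$ is symmetric for $\langle\cdot,\cdot\rangle$, and $R$ contains derivatives of $f$ of order at most $N-1$.

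We include $R$ in the canonical current of the equations of variation by setting
$$\dot J_V^\mu=-(\partial^\alpha\mathcal G)^{\mu\zeta}\dot f_{\nu\zeta}V^\nu+V^\mu\big(\tfrac12\langle\mathcal G'\dot f,\dot f\rangle+\langle R,\dot f\rangle\big).$$
Apply (4.2) to the constant fields $T$ and $k$. Since $X=T+hk$, we get
$$\partial_\mu\dot J^\mu_X=\tfrac12\langle(X\mathcal G')\dot f,\dot f\rangle+\langle XR,\dot f\rangle-h'\langle\partial^\alpha\mathcal G,du\wedge i_k\dot f\rangle.\tag{6.6}$$
The flux is
$$\dot J_X^u=-\langle\partial^\alpha\mathcal G,du\wedge i_X\dot f\rangle+\tfrac12\langle\mathcal G'\dot f,\dot f\rangle+\langle R,\dot f\rangle.\tag{6.7}$$
Using (3.8), we split $\dot J_X^0$ and the right-hand sides of (6.6)–(6.7) into quadratic, cubic and quartic parts.

*Quadratic terms.* The linear part of $R$ is $du\wedge[\partial^\alpha,M]\beta$. By (3.1), (3.2) and Proposition 4.2, the quadratic parts of $\dot J^0_X$ and $\dot J_X^u$ are bounded below by
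$$c|\partial^\alpha f|^2-C\sum_{|\alpha'|<|\alpha|}|\partial^{\alpha'}f|^2\qquad\text{and}\qquad c|\partial^\alpha f|_k^2-C\sum_{|\alpha'|<|\alpha|}|\partial^{\alpha'}\beta|^2,$$
respectively. By (3.1), the quadratic part of (6.6) is $O\big(\chi\sum_{|\alpha'|\le N}|\partial^{\alpha'}\beta|^2\big)$.

Let $J$ be the sum of the currents $\dot J_X$ over $|\alpha|\le N$, with weights $\theta^{|\alpha|}$. For a small fixed $\theta>0$, the quadratic parts of $J^0$ and $J^u$ control $\sum|\partial^\alpha f|^2$ and $\sum|\partial^\alpha f|_k^2$. The rest of $J^0$ is $O(\eta\sum|\partial^\alpha f|^2)$, by Sobolev embedding. For large $\gamma$, the quadratic flux in (6.2) absorbs the quadratic part of the divergence.

*Cubic terms.* The only good component of $du\wedge i_X\dot f$ that can be nonzero is its $\rho$ component, which equals that of $\dot f$. The good components of $du\wedge i_k\dot f$ vanish. By Lemma 3.2, each cubic term in (6.6)–(6.7) is thus bounded by a multiple of
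$$\chi\,|\partial^{\alpha_1}f_1||\partial^{\alpha_2}f_2||\partial^\alpha f_3|,\qquad|\alpha_1|+|\alpha_2|\le N+1,\quad|\alpha_1|,|\alpha_2|\le N.\tag{6.8}$$
Here $f_1,f_2,f_3$ are components of $f$, and at least two of them are good.

Cover $[0,t_*]$ by unit intervals $\Delta\subset[0,t_*]$ with bounded overlap. Let $\delta_\Delta=\|f\|_{W^{1,\infty}(\Delta\times\mathbb R^3)}$, and let $\mathcal F_\Delta$ be the part of $\mathcal F$ coming from $\Delta$. By (6.1), $\sum\delta_\Delta^2\lesssim\eta^2$.

The domains $\{t\in\Delta,\ u\in\mathcal U\}$ are translates of one convex polyhedral domain. On them, with a uniform constant, we have the Gagliardo–Nirenberg product estimate
$$\|\partial^{\alpha_1}\varphi\,\partial^{\alpha_2}\psi\|_{L^2}\lesssim\|\varphi\|_{W^{1,\infty}}\|\psi\|_{H^N}+\|\psi\|_{W^{1,\infty}}\|\varphi\|_{H^N}$$
for the indices in (6.8). All norms here are spacetime norms.

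If $f_3$ is good, apply this estimate to $f_1,f_2$ and keep the weight with $f_3$. Otherwise both $f_1$ and $f_2$ are good, and we apply it to $\langle u\rangle^{-1}f_1$ and $\langle u\rangle^{-1}f_2$. Commuting the weight with derivatives only produces terms of the same kind and lower order. In either case, the integral of (6.8) over $\Delta\times\mathbb R^3$ is
$$O\big(\delta_\Delta\mathcal E^{1/2}\mathcal F_\Delta^{1/2}\big).$$

*Quartic terms.* Each is a bounded coefficient, times a component of $\dot f$, times at least three further factors $\partial^{\alpha_i}f$ with $|\alpha_i|\le N$ and $\sum|\alpha_i|\le N+1$. The corresponding product estimate bounds its integral over $\Delta\times\mathbb R^3$ by $C\delta_\Delta^2\mathcal E$.

Summing over $\Delta$ and using (6.2), we obtain
$$\mathcal E+\mathcal F\lesssim\mathcal N(0)^2+\eta\,\mathcal E^{1/2}\mathcal F^{1/2}+\eta^2\mathcal E.$$
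The lemma follows for small $\eta$. ∎

## 7. Local Existence and the Continuation Principle

In this section, we reduce the equations to a symmetric hyperbolic system. The use of the Poynting vector for this purpose is due to Brenier [Br] and Serre [Se].

We call data **admissible** if $\operatorname{div}D=\operatorname{div}B=0$, and we measure their size by
$$\varepsilon=\|\tilde f(0)\|_{H^N}+\|\langle x\rangle\tilde f(0)\|_{L^2}.\tag{7.1}$$

**Proposition 7.1.** *Let $N\ge7$ and $t_0>0$. Admissible data with sufficiently small $\varepsilon$ have a unique solution on $[0,t_0]$, with*
$$\tilde f\in C\big([0,t_0];H^N\cap\langle x\rangle^{-1}L^2\big)$$
*of norm at most $C(t_0)\varepsilon$. The solution continues in this class as long as its $H^N$ norm stays below a fixed small constant. Additional Sobolev regularity persists.*

*Proof.* The function $\mathscr H(D,B)=D\cdot E-\mathscr L$ has gradient $(E,H)$. Let $y=\vec X/X^0$, and consider
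$$\partial_tD-\operatorname{curl}H+y\operatorname{div}D=0,\qquad\partial_tB+\operatorname{curl}E+y\operatorname{div}B=0.\tag{7.2}$$
Both divergences solve $\partial_tq+\operatorname{div}(yq)=0$. For admissible data, (7.2) is therefore equivalent to (3.9).

With $y$ frozen, (7.2) reads
$$(\partial_t+y\cdot\nabla)D=\operatorname{curl}(H-y\times D),\qquad(\partial_t+y\cdot\nabla)B=-\operatorname{curl}(E+y\times B).$$
The pair $(E+y\times B,\,H-y\times D)$ is the gradient of $\mathscr H-y\cdot(D\times B)$. The Hessian of this function in $(D,B)$ therefore symmetrizes (7.2). At $\bar F$, half of this Hessian, evaluated on a variation $\dot f$, is
$$\tfrac12(\dot D\cdot\dot E+\dot H\cdot\dot B)-y\cdot(\dot D\times\dot B)=L_X^0[\dot f]/X^0.$$
By Proposition 4.2, it is uniformly positive.

Thus $\tilde f$ solves a symmetric hyperbolic system that has zero as a solution, and whose coefficients have bounded derivatives. Existence, uniqueness, continuation, persistence of regularity and the $H^N$ bound follow from the classical theory [Ka, Ma]. The weighted statement follows from the $L^2$ estimate with bounded approximations of $\langle x\rangle$. ∎

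## 8. Global Stability

In this section, we state and prove the main theorems.

### 8.1. A single plane wave

**Theorem 1.** *Let $\bar F$ be a plane wave (1.2) satisfying (1.3)–(1.4), and let $N\ge7$. There are $\varepsilon_0>0$ and $C>0$ such that admissible data of size $\varepsilon\le\varepsilon_0$, in the sense of (7.1), have a unique classical solution $F=\bar F+f$ of (1.1) on $[0,\infty)\times\mathbb R^3$. For all $t\ge0$,*
$$\|f(t)\|_{H^N}\le C\varepsilon,\qquad\|\nabla^nf(t)\|_{L^\infty}\le C\varepsilon\langle t\rangle^{-1+(n+2)/N}\quad(0\le n\le N-2).$$
*Moreover, there is a solution $f_\infty$ of the linear Maxwell equations such that*
$$\lim_{t\to\infty}\|f(t)-f_\infty(t)\|_{H^{N-1}}=0.$$

*Proof.* Suppose first that $\tilde f(0)\in H^\infty$. By Proposition 7.1 and (3.10), the solution exists on $[0,1]$, with $\mathcal N\lesssim\varepsilon$ there. The function $\mathcal N$ is continuous. On any interval $[0,t_*]$, $t_*\ge1$, on which $\mathcal N\le\eta$, Proposition 6.1 gives $\mathcal N\le C\varepsilon$. This is at most $\eta/2$ if $\varepsilon_0$ is small. By continuation, the solution is global and $\mathcal N\lesssim\varepsilon$.

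For general data, mollify $\tilde f(0)$. This preserves the constraints and increases $\varepsilon$ by at most a fixed factor. The corresponding solutions converge in $L^2$, locally uniformly in time, by the $L^2$ estimate for (7.2). The bound on $\mathcal N$ passes to the limit. Proposition 5.1 then gives the decay.

It remains to prove scattering. Let $\Xi$ be any linear Maxwell field with $H^1$ data. From (3.7) and (3.9),
$$\frac d{dt}(\tilde f,\Xi)_{L^2}=\int\langle W_aF_{(a)},\partial_t\Xi\rangle\,dx.$$
By (3.1), the integrand is bounded by
$$C|I(F)|\big(\chi^{1/2}|\partial_t\Xi|_k+|f||\partial_t\Xi|\big).$$
Applying (6.2) to the Maxwell energy current of $\partial_t\Xi$ gives
$$\int_0^\infty\!\!\int\chi|\partial_t\Xi|_k^2\lesssim\|\Xi(0)\|_{H^1}^2.$$
Also, $\|I(F)(t)\|_{L^2}\lesssim\varepsilon\langle t\rangle^{-1}$ by (5.1). For $t_2\ge t_1\ge1$, it follows that
$$\big|(\tilde f,\Xi)_{L^2}(t_2)-(\tilde f,\Xi)_{L^2}(t_1)\big|\lesssim\varepsilon\,t_1^{-1/2}\|\Xi(0)\|_{H^1}.$$

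The pullback of $\tilde f(t)$ to time zero by the linear flow is therefore Cauchy in $H^{-1}$. It is bounded in $H^N$, so it converges in $H^{N-1}$. Let $f_\infty$ be the linear solution with the limit as its data. Finally, $f-\tilde f$ tends to zero in $L^2$ by (3.10), and hence in $H^{N-1}$ by interpolation. ∎

### 8.2. Two waves and plane-symmetric MBI solutions

**Theorem 2.** *The conclusions of Theorem 1 also hold for the following backgrounds $\bar F$.*

*(a) For any $W$: the sum of two plane waves that satisfy (1.4), have compactly supported profiles, travel in the directions $\pm x^1$, and are supported in closed slabs that are disjoint for $t\ge0$.*

*(b) For the MBI system: any smooth solution on $[0,\infty)\times\mathbb R^3$ that depends only on $(t,x^1)$ and whose data vanish for large $|x^1|$.*

*Proof.* (a) Choose a bounded interval $\mathcal U$ for each wave so that the corresponding slabs still have disjoint closures for $t\ge0$. In (4.4), add one correction for each wave. In (6.2), use the product of the two weights.

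Near each point, at most one wave, one correction and one nonconstant weight are present. Every pointwise identity and estimate of Sections 3–7 therefore holds there, with the good components taken relative to that wave. Formula (6.2) now contains one flux integral for each slab, and each absorbs the errors supported in its own slab. The cubic terms in Lemma 6.3 and the flux term in the scattering argument are estimated on the two slabs separately. The rest of the proof of Theorem 1 is unchanged.

(b) Let $P=D\times B$ and $\mathfrak h=(1+|D|^2+|B|^2+|P|^2)^{1/2}$. For the MBI system we have [Br, Sp1]
$$\mathscr H=\mathfrak h-1,\qquad E=\frac{D+B\times P}{\mathfrak h},\qquad H=\frac{B-D\times P}{\mathfrak h}.\tag{8.1}$$

We first show that the background is eventually of type (a), using the linearization of the one-dimensional equations in mass coordinates (cf. [Br]). In this paragraph and the next we omit bars. The background has compact support in $x^1$ at each time. The constraints give $D_1=B_1=0$, so $P=P_1\mathbf e_1$. The equations and the conservation of energy become
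$$\partial_tB+\partial_1\frac{P_1B+\mathbf e_1\times D}{\mathfrak h}=0,\qquad\partial_tD+\partial_1\frac{P_1D-\mathbf e_1\times B}{\mathfrak h}=0,\qquad\partial_t\mathfrak h+\partial_1P_1=0.$$
Define $s$ by $ds=\mathfrak h\,dx^1-P_1\,dt$. In the coordinates $(t,s)$, the pair $(D,B)/\mathfrak h$ solves the linear one-dimensional Maxwell equations with compactly supported data.

After some time $t_0$, this pair consists of two separated pulses, with $B=\mathbf e_1\times D$ on the right one and $B=-\mathbf e_1\times D$ on the left one. On both, (8.1) gives $E=D$ and $H=B$. Thus for $t\ge t_0$ the background solves the linear Maxwell equations in $(t,x^1)$, and it is of type (a).

On $[0,t_0]$ we use (7.2) with $y=\bar P/\bar{\mathfrak h}$. At the background, the Hessian of $\mathscr H-y\cdot(D\times B)$ equals the Hessian of $\mathfrak h$, regarded as a function on $\mathbb R^9$, evaluated on $(\dot D,\dot B,\dot D\times\bar B+\bar D\times\dot B)$. This is positive definite. The proof of Proposition 7.1 therefore applies, and shows that the perturbation has size $O(\varepsilon)$ at time $t_0$. Part (a), applied from that time, completes the proof. ∎
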